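\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\Gal}{Gal}
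\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\dlog}{dlog}

\title{A character identity for the mod $p$ Jacquet--Langlands functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Scholze's functor, from admissible mod $p$ representations of $\GL_n(F)$ to representations of the unit group of the division algebra of invariant $1/n$, satisfies the Jacquet--Langlands character relation for suitably defined Brauer characters. It follows that the functor multiplies Iwasawa ranks by $n$, and that it transfers Breuil--M\'ezard cycles according to the rule of Gee--Geraghty and Dotto. The results hold for every $n$ and every $p$-adic field $F$. They apply to all admissible representations if $\GL_n(F)$ has no element of order $p$, and to those of finite injective dimension over $\GL_n(\cO_F)$ in general. The proof is local, and rests on the structure of $p$-adic nearby cycles for the first Drinfeld covering.
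\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $F$ be a finite extension of $\Q_p$ with ring of integers $\cO$ and residue field $\F_q$, and let $C$ be the completion of an algebraic closure of $F$. Fix $n\ge 2$, let $G=\GL_n(F)$, and let $D$ be the central division algebra over $F$ of invariant $1/n$. Our coefficients lie in a finite field $k\supset\F_{q^n}$.

The Jacquet--Langlands correspondence between complex representations of $G$ and $D^\times$ is characterized by an identity of characters on elliptic elements. For $\ell\neq p$, this identity can be recovered from the $\ell$-adic cohomology of the Lubin--Tate and Drinfeld towers by trace formulas, as was shown by Faltings \cite{Fal94}, Strauch \cite{Str08a}, Mieda \cite{Mie14} and, for general local Shimura varieties, Hansen--Kaletha--Weinstein \cite{HKW22}. The correspondence modulo $\ell$ is characterized by Brauer characters \cite{Dat12}.

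Modulo $p$, the situation is reversed. Scholze \cite{Sch18} attaches to an admissible $k$-representation $\pi$ of $G$ a complex
\[ \cS(\pi)=R\Gamma_{\text{\'et}}(\mathbb{P}^{n-1}_C,\mathcal{F}_\pi), \]
whose cohomology groups $\cS^i(\pi)$ are admissible representations of $D^\times$, but the construction comes with no formula relating $\cS(\pi)$ to $\pi$. This contrast is pointed out by Hansen--Mann \cite[\S1.1]{HM22}. For $n=2$, non-vanishing and dimension results have been obtained by global methods \cite{Pas22,DPS23}. For general $n$, \cite[Thms 1.5 and 1.6]{HM22} compare the Gelfand--Kirillov dimensions of $\pi$ and $\cS(\pi)$ up to an error of $2n-2$, and the lower bound assumes $\cS(\pi)\ne0$.

In this article, we establish the missing character relation. Let $K=\GL_n(\cO)$. Let $I\subset K$ be the pro-$p$ Iwahori subgroup and $P=1+\mathfrak{m}_D\subset\cO_D^\times$; these are Sylow pro-$p$ subgroups. We consider representations such that
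\begin{equation}\tag{$*$}\label{star}
H^i(I,\pi)=0\quad\text{for } i\gg0 .
\end{equation}
This holds if $\pi|_K$ is injective. By \cite{Ser65}, it holds for \emph{every} $\pi$ when $G$ has no element of order $p$, that is, when $[F(\zeta_p):F]>n$. For $F=\Q_p$, this means $p>n+1$.

The irreducible smooth $k$-representations of $\cO_D^\times$ are the characters $\theta$ of $T=\cO_D^\times/P=\F_{q^n}^\times$. Following Gee--Geraghty \cite{GG15} and Dotto \cite{Dot}, we let $\JL(\theta)$ be $(-1)^{n-1}$ times the reduction mod $p$ of the Deligne--Lusztig induction of the Teichm\"uller lift of $\theta$. We view it as a virtual representation of $K$. We write $\chi(U,-)$ for the Euler characteristic of the cohomology of a profinite group $U$.

\begin{thm}[cf.\ \ref{main} and \ref{char}]\label{introA}
Let $\pi$ be an admissible $k$-representation of $G$ satisfying \eqref{star}. Then $H^*(P,\cS(\pi))$ is finite dimensional and, for every character $\theta:T\to k^\times$,
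\[ \chi\big(\cO_D^\times,\theta\otimes\cS(\pi)\big)=(-1)^{n-1}\,n\cdot\chi\big(K,\JL(\theta)\otimes\pi\big). \]
Equivalently, if $t\in\cO_D^\times$ and $g\in K$ have finite order prime to $p$ and the same minimal polynomial, of degree $n/b$, then
\[ \Theta_{\cS(\pi)}(t)=(-1)^{b-1}\,n\cdot\Theta_\pi(g), \]
where $\Theta$ denotes the Brauer character defined in \ref{defchar}.
\end{thm}

One expects $\cS(\pi)$ to behave like the tensor product of an $n$-dimensional Galois representation with the transfer of $\pi$, placed in degree $n-1$. After division by $(-1)^{n-1}n$, the case $b=1$ of the second formula is the classical relation on regular elliptic elements. The case $t=g=1$ computes the rank $\rk$ over the Iwasawa algebra.

\begin{corro}[cf.\ \ref{rank} and \ref{inj}]\label{introB}
For $\pi$ as above,
\[ \sum_i(-1)^{n-1-i}\rk_P\cS^i(\pi)=n\cdot\rk_I\pi . \]
In particular, if $\pi$ has maximal Gelfand--Kirillov dimension, so does some $\cS^i(\pi)$. If $\pi|_K$ is injective, then $\rk_P\cS^{n-1}(\pi)=n\cdot\dim_k\pi^I$, and the other $\cS^i(\pi)$ have rank zero.
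\end{corro}

For representations with a central character, the same formula holds with $I$ and $P$ replaced by their subgroups of determinant one and of reduced norm one (cf.\ \ref{SL}).

We prove Theorem \ref{introA} for families over a complete local ring, with dimensions replaced by multiplicities. Here is a special case.

\begin{thm}[cf.\ \ref{main}]\label{introC}
Let $R$ be a complete noetherian local $k$-algebra with residue field $k$. Let $\pi$ be an admissible $R[G]$-module which is injective as a smooth $k[K]$-module, and put $M(\sigma)=((\sigma\otimes\pi)^K)^\vee$. Then, at every generic point $\p$ of the support of $(\pi^I)^\vee$,
\[ \sum_i(-1)^{n-1-i}\len_{\p}H^i\big(\cO_D^\times,\theta\otimes\cS(\pi)\big)^\vee=n\cdot\len_{\p}M(\JL(\theta)). \]
\end{thm}

This applies to the reduction mod $p$ of the patched modules of \cite{CEG16}. The transfer of Breuil--M\'ezard cycles constructed in \cite{GG15,Dot} is thus realized by Scholze's functor, for purely local reasons.

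Let us also say what we do not prove. When $G$ has $p$-torsion, we do not know how to remove \eqref{star}. Moreover, the character of a small representation can vanish identically, so our results do not decide whether $\cS(\pi)\neq0$ for every $\pi\neq0$.

\subsection{The proof of the main result}

The $\ell$-adic arguments use the finiteness of the cohomology of quasi-compact pieces of the towers. This fails with $\F_p$-coefficients, already for a disc. We therefore pass to coherent cohomology before applying a trace formula.

By the isomorphism between the two towers, $R\Gamma(\cO_D^\times,\theta\otimes\cS(\pi))$ is the equivariant cohomology of the first Drinfeld covering $\Sigma_C$, with coefficients in $\pi\otimes\theta$. Tate's Euler characteristic formula lets us replace $C$ by a finite extension $E$ of $F$. For a suitable $E$, the covering has a semistable model which is a tame stack, and its nearby cycles carry the finite filtration of Bloch--Kato and Hyodo. This filtration was used on the Drinfeld tower in dimension one by Colmez--Dospinescu--Nizio{\l} \cite{CDN23}, to prove a finiteness theorem.

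In the alternating sum, all the graded pieces cancel except for copies of the logarithmic de Rham complex. The singular strata of the special fibre contribute nothing to the Euler characteristic of that complex. There remain $n$ orbits of irreducible components, which explains the factor $n$. On each of them, the coherent Lefschetz formula produces the Deligne--Lusztig character.

\subsection{Outline of the paper}

Section \ref{S2} introduces Euler characteristics and characters of admissible representations. In section \ref{S3}, we pass to the Drinfeld side and construct the model. Section \ref{S4} compares \'etale and coherent Euler characteristics, and section \ref{S5} contains the fixed point computation. The main results are deduced in section \ref{S6}.

\subsection{Conventions and notations}

We fix a uniformizer $\varpi$ of $F$, and put $N=q^n-1$, $G^0=\det^{-1}(\cO^\times)\subset G$ and $H=G^0\times T$. We lift $T$ to a subgroup of $\cO_D^\times$. Representations are smooth, group cohomology is continuous, and $(-)^\vee$ is the Pontryagin dual. For a module $M$ over a commutative ring, $\len_\p M$ is the length of $M_\p$.

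An element of a group is \emph{$p$-regular} if it has finite order prime to $p$. The Brauer character of a finite dimensional virtual representation $\tau$ is denoted $\beta_\tau$. A $p$-regular element $g\in G$ \emph{matches} $t\in T$, written $g\sim t$, if they have the same minimal polynomial over $F$. Each $t$ is matched by exactly one conjugacy class of $K$. If $t$ has degree $a$ and $n=ab$, we put
\[ \varepsilon(t)=\prod_{i=1}^{b-1}(1-q^{ai}). \]
The only property of $\JL$ that we use is the following formula for $p$-regular $g\in K$ (see \cite{DL76} and \cite[\S2]{Dot}), which may serve as a definition:
\begin{equation}\label{DL}
\beta_{\JL(\theta)}(g)=(-1)^{n-1}\sum_{t\in T,\ g\sim t}\varepsilon(t)\,\beta_\theta(t).
\end{equation}

\section{Euler characteristics of admissible representations}\label{S2}

In this section, we set up the numerical invariants that appear in our statements.

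\subsection{Small complexes}\label{setup}

Let $R$ be a complete noetherian local $k$-algebra with residue field $k$. An $R$-module is \emph{discrete} if each of its elements is killed by a power of the maximal ideal. A representation $\pi$ of $G$ on a discrete $R$-module is \emph{admissible} if $\pi^\vee$ is finitely generated over $R[[K]]$, and likewise for $D^\times$. The cohomology groups of a compact open subgroup with values in an admissible representation have finitely generated duals over $R$.

From now on, we fix an admissible $\pi\neq0$ satisfying \eqref{star}. We let $Z_\pi\subset\Spec R$ be the support of $\bigoplus_iH^i(I,\pi)^\vee$, and we fix a generic point $\p$ of $Z_\pi$. For Theorem \ref{introA}, one takes $R=k$ and $\p=0$.

\begin{defi}
A complex $A$ of discrete $R$-modules is \emph{small} if $\bigoplus_iH^i(A)^\vee$ is finitely generated and supported on $Z_\pi$. We then put $\chi(A)=\sum_i(-1)^i\len_\p H^i(A)^\vee$. We abbreviate $\chi(R\Gamma(U,V))$ to $\chi(U,V)$.
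\end{defi}

If two terms of an exact triangle are small, so is the third, and $\chi$ is additive.

\begin{lemma}\label{small}
Let $U\subset G$ be a compact open subgroup, and let $\tau$ be a finite dimensional $k$-representation of $U$. Then $R\Gamma(U,\tau\otimes\pi)$ is small, and $\chi(U,\tau\otimes\pi)$ is an additive function of $\beta_\tau$.
\end{lemma}

\begin{proof}
After conjugation, $U\subset K$, and by Shapiro's lemma we may assume that $U=K$. The complex is then a direct summand of $R\Gamma(I,\tau\otimes\pi)$. The latter is small, because $\tau|_I$ is a successive extension of trivial representations. Finally, $\chi(U,\tau\otimes\pi)$ is additive in $\tau$, and $\beta_\tau$ determines the class of $\tau$ in the Grothendieck group.
\end{proof}

We will need Tate's local Euler characteristic formula with coefficients in $R$.

\begin{lemma}\label{Tate}
Let $E/\Q_p$ be finite, and let $W$ be a smooth representation of $\Gal_E$ on a discrete $R$-module, with $W^\vee$ finitely generated. If $\q$ is a prime with $\len_\q W^\vee<\infty$, then
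\[ \sum_{a=0}^2(-1)^a\len_\q H^a(E,W)^\vee=-[E:\Q_p]\cdot\len_\q W^\vee . \]
\end{lemma}

\begin{proof}
Let $\Lambda=\F_p[[\Gal_E]]$ and $d=[E:\Q_p]$. Let $Q_2\to Q_1\to Q_0$ be the minimal projective resolution of $\F_p$ by compact $\Lambda$-modules. For a simple module $L$, we have $\Hom(Q_a,L)=H^a(E,L)$. A compact projective module is determined by its homomorphisms to the simple modules. Hence Tate's formula for finite modules gives $Q_1\cong Q_0\oplus Q_2\oplus\Lambda^d$. Moreover, $Q_0$ and $Q_2$ are direct summands of $\Lambda$, since $H^0(E,L)$ and $H^2(E,L)$ have dimension at most $\dim L$.

The terms of $\Hom(Q_\bullet,W)$ are therefore $R$-modules of the form $W_0$, $W_0\oplus W_2\oplus W^d$ and $W_2$, where $W_0$ and $W_2$ are direct summands of $W$. The formula follows.
\end{proof}

\subsection{Ranks and Brauer characters}

In this subsection, $R=k$. Let $U$ be a compact $p$-adic Lie group, and let $U'\subset U$ be an open uniform subgroup. For an admissible representation $W$ of $U$, we put
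\[ \rk_UW=[U:U']^{-1}\operatorname{rank}_{k[[U']]}W^\vee . \]
This does not depend on $U'$. It is nonzero exactly when $W$ has Gelfand--Kirillov dimension $\dim U$.

\begin{lemma}\label{rankchi}
Assume that $U$ is pro-$p$. Let $V$ be a bounded complex with admissible cohomology, such that $H^*(U,V)$ is finite dimensional. Then $\chi(U,V)=\sum_i(-1)^i\rk_UH^i(V)$.
\end{lemma}

\begin{proof}
The ring $k[[U]]$ is local and noetherian. The terms of the minimal free resolution of $V^\vee$ have ranks $\dim H^i(U,V)$, so this resolution is bounded. We conclude by additivity of the rank.
\end{proof}

Now let $U$ be $K$ or $\cO_D^\times$, and let $V$ be a bounded complex whose total cohomology on a Sylow pro-$p$ subgroup is finite dimensional. As in Lemma \ref{small}, $\chi(U,\tau\otimes V)$ is an additive function of $\beta_\tau$. The irreducible Brauer characters form a basis of the functions on the finite set of $p$-regular classes of $U$. Hence there are unique numbers $c_V(u)$ such that, for all finite dimensional $\tau$,
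\begin{equation}\label{cV}
\chi(U,\tau\otimes V)=\sum_{[u]\ p\text{-regular}}c_V(u)\,\beta_\tau(u).
\end{equation}
For $V=k$, this is Serre's Euler--Poincar\'e distribution \cite{Ser98}.

\begin{defi}\label{defchar}
Given a Haar measure on the centralizer $Z_U(u)$, the \emph{Brauer character} of $V$ at $u$ is $\Theta_V(u)=\operatorname{vol}(Z_U(u))\cdot c_V(u)$.
\end{defi}

For a finite group of order prime to $p$, with the counting measures, this recipe gives the usual Brauer character. If $g\sim t$, the centralizers of $g$ in $G$ and of $t$ in $D^\times$ are inner forms of each other. We use the measures with
\[ \operatorname{vol}(Z_K(g))=1,\qquad\operatorname{vol}(Z_{\cO_D^\times}(t))=|\varepsilon(t)|^{-1}, \]
which correspond under the usual transfer of measures between inner forms.

\section{The first Drinfeld covering}\label{S3}

In this section, we express the cohomology of $\cO_D^\times$ with values in $\cS(\pi)$ in terms of a semistable formal stack.

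For an adic space $X$ with a continuous action of a locally profinite group $\Gamma$, we write $R\Gamma(X/\Gamma,-)$ for the cohomology of the equivariant \'etale site of \cite[\S2]{Sch18}, or equivalently of the quotient v-stack. We use the same notation for a scheme, provided that each quasi-compact open subscheme is fixed pointwise by an open subgroup. A smooth representation of $\Gamma$ defines a sheaf on these sites.

\subsection{The two towers}

Let $\cM$ be the Lubin--Tate space at infinite level over $C$, with its action of $G\times D^\times$. Let $\Omega$ be Drinfeld's space of dimension $n-1$ over $F$. It parametrizes the lines of an $n$-dimensional representation of $G$ that lie in no $F$-rational hyperplane. Depending on conventions, this representation is the standard one or its dual, and the choice plays no role below. We use the following facts.

\begin{thm}\label{towers}\leavevmode
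\begin{enumerate}
\item There are a $D^\times$-equivariant $G$-torsor $\cM\to\mathbb{P}^{n-1}_C$ and a $G$-equivariant $D^\times$-torsor $\cM\to\Omega_C$.
\item There is a continuous map $\delta:|\cM|\to F^\times$ with $\delta((g,d)x)=\Nrd(d)\det(g)^{-1}\delta(x)$.
\item Let $\cM^0=\delta^{-1}(\cO^\times)$ and $\Sigma_C=\cM^0/P$. The $G^0$-equivariant \'etale $T$-torsor $\Sigma_C\to\Omega_C$ is defined over the completion $\breve F$ of the maximal unramified extension of $F$.
\item Let $\widetilde{\mathbb H}$ be the universal cover of the one-dimensional formal $\cO$-module of height $n$, on which $D$ acts. Then $\cM(C)$ is a set of injective $F$-linear maps $\alpha:F^n\to\widetilde{\mathbb H}(\cO_C)$, with $(g,d)\alpha=d\circ\alpha\circ g^{-1}$.
\end{enumerate}
\end{thm}

\begin{proof}
Points (1) and (3) express the isomorphism with the Drinfeld tower, see \cite{Fal02}, \cite{FGL08} and \cite[\S7.2]{SW13}. Point (2) is \cite{Str08b}. For (4), which fixes our normalization of the actions, see \cite[\S6]{SW13} and \cite[\S2]{Wei16}.
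\end{proof}

The sheaf $\mathcal F_\pi$ is obtained by descending the constant sheaf $\pi$ along the first torsor.

\begin{thm}[{\cite[Thms 3.2 and 4.4]{Sch18}}]\label{Scholze}
The $R[D^\times]$-modules $\cS^i(\pi)$ are admissible, and vanish for $i>2n-2$. If $R=k$ and $\pi|_K$ is injective, they vanish for $i>n-1$.
\end{thm}

Fix a character $\theta:T\to k^\times$, and let $V=\pi\otimes\theta$, a representation of $H=G^0\times T$. By (1) and (2), we have
\[ [\mathbb P^{n-1}_C/\cO_D^\times]=[\cM^0/(G^0\times\cO_D^\times)]=[\Sigma_C/H], \]
and $\theta\otimes\mathcal F_\pi$ corresponds to $V$. Therefore
\begin{equation}\label{flip}
R\Gamma\big(\cO_D^\times,\theta\otimes\cS(\pi)\big)\cong R\Gamma(\Sigma_C/H,V).
\end{equation}

\subsection{Descent to a $p$-adic field}

Recall that $G^0$ acts on the Bruhat--Tits building of $\operatorname{PGL}_n(F)$ with finitely many orbits of simplices, and preserves the types of vertices. The stabilizer $G_\sigma\subset G^0$ of a simplex $\sigma$ is compact open, and fixes each vertex of $\sigma$. There are $n$ orbits of vertices, and the stabilizer of a vertex is conjugate to $K$ in $G$.

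\begin{lemma}\label{descent}
The equivariant torsor $\Sigma_C$ comes from a $G^0$-equivariant $T$-torsor $\Sigma\to\Omega_{E_0}$, for some finite unramified extension $E_0/F$. For every finite extension $E/E_0$, the action of $\Gal_E$ on $H^b(\Sigma_C/H,V)$ is smooth, and there is a spectral sequence
\[ H^a\big(E,H^b(\Sigma_C/H,V)\big)\Longrightarrow H^{a+b}(\Sigma_E/H,V). \]
\end{lemma}

\begin{proof}
For a vertex $v$, let $U_v\subset\Omega$ be the quasi-compact open subset lying over the part of the building where the barycentric coordinate of $v$ is at least $1/n$. These subsets cover $\Omega$, and those attached to distinct vertices of the same type are disjoint. Their nonempty intersections are the quasi-compact sets $U_\sigma=\bigcap_{v\in\sigma}U_v$.

By Mayer--Vietoris, the cohomology of $\Omega/G^0$ is computed from that of finitely many $U_\sigma/G_\sigma$. As $U_\sigma$ is qcqs and $G_\sigma$ is profinite, the cohomology over the completion of an algebraic extension is the colimit of the cohomologies over its finite subextensions (\cite[\S2.4]{Hub96}). We apply this to $\breve F$ and to the class of the torsor in $H^1(\Omega_{\breve F}/G^0,T)$, and obtain the first claim.

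The same argument gives $H^b(\Sigma_C/H,V)=\varinjlim_{E'}H^b(\Sigma_{E'}/H,V)$, where $E'$ runs through the finite Galois extensions of $E$. We conclude by taking the colimit of the Hochschild--Serre spectral sequences.
\end{proof}

We put $\varpi_E=\varpi^{1/N}$ and $E=E_0(\varpi_E)$. Since $p-1$ divides $N$, we can enlarge the unramified extension $E_0$ so that $\mu_N\subset E_0$ and $\mu_p\subset E$. Let $\kappa$ be the common residue field of $E_0$ and $E$, let $f=[\kappa:\F_p]$, and let $e$ be the absolute ramification index of $E$.

\subsection{A semistable model}\label{model}

Let $\fX$ be the standard formal model of $\Omega_{E_0}$ (see \cite{Mus78}), and let $Y$ be its special fibre. This model is strictly semistable and $G$-equivariant. The irreducible components $Y_v$ of $Y$ are indexed by the vertices of the building. Their nonempty intersections are the smooth projective varieties $Y_\sigma=\bigcap_{v\in\sigma}Y_v$, for $\sigma$ a simplex. Let $Y^{(r)}$ be the union of the $Y_\sigma$ with $\dim\sigma=r$.

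If $v$ is the class of a lattice $L$, then $Y_v^\circ=Y_v\setminus Y^{(1)}$ is the variety of lines in $L/\varpi L$ that lie in no $\F_q$-rational hyperplane. We let $\omega^j_Y$ be the locally free sheaf of logarithmic $j$-forms over the log point. Its restriction to $Y_v$ is $\Omega^j_{Y_v}(\log\partial_v)$, where $\partial_v=Y_v\setminus Y_v^\circ$. We let $H$ act on $Y$ through $G^0$.

Let $\widetilde\fX$ be the formal stack over $\fX\otimes\cO_E$ which classifies an $N$-th root of each Cartier divisor $Y_v$, together with an isomorphism between the product of these roots and the root $\operatorname{div}(\varpi_E)$ of $\operatorname{div}(\varpi)$. It carries an $\cO_E$-linear action of $G$. Over an affine open $\Spf B\subset\fX$ on which the components have equations $t_0,\dots,t_r$ with $t_0\cdots t_r=\varpi$, it is $[\Spf B'/\Delta]$, where
\[ B'=B[u_0,\dots,u_r]/(u_i^N-t_i),\qquad u_0\cdots u_r=\varpi_E,\qquad\Delta=\ker(\mu_N^{r+1}\to\mu_N). \]
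Thus $\widetilde\fX$ is a semistable Deligne--Mumford stack over $\cO_E$, with generic fibre $\Omega_E$. It agrees with $\fX\otimes\cO_E$ away from $Y^{(1)}$.

By Abhyankar's lemma, $\Sigma_E$ extends uniquely to an \'etale $T$-torsor over each $\Spf B'$. We obtain an equivariant \'etale $T$-torsor $\fS\to\widetilde\fX$, so that $\fS$ is a semistable model of $\Sigma_E$ with an action of $H$. Let $S$ be its special fibre, let $\rho:S\to Y$ be the projection, and put $\cN=\rho_*\cO_S$.

\begin{lemma}\label{rho}
The functor $\rho_*$ is exact on \'etale $\F_p$-sheaves and preserves coherence. Moreover, $\rho_*\omega^j_S=\omega^j_Y\otimes\cN$ equivariantly, and $\rho$ is an \'etale $T$-torsor over each $Y_v^\circ$.
\end{lemma}

\begin{proof}
Locally, $\rho_*$ is a finite pushforward followed by the invariants under $\Delta$, whose order is prime to $p$. Since $\dlog t_i=N\dlog u_i$, we have $\omega^j_S=\rho^*\omega^j_Y$, and we apply the projection formula. The last assertion is clear from the construction.
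\end{proof}

\section{Comparison of \'etale and coherent Euler characteristics}\label{S4}

Let $\cG$ be an $\F_p$-sheaf on the $H$-equivariant \'etale site of $Y$. We call $\cG$ \emph{small} if $R\Gamma(Y/H,\cG\otimes_{\F_p}V)$ is small, and we then write $\chi(\cG)$ for the Euler characteristic of this complex. The aim of this section is the following formula.

\begin{pro}\label{compare}
The complex $R\Gamma(\Sigma_C/H,V)$ and the sheaves $\omega_Y^j\otimes\cN$ are small, and
\[ f\cdot\chi\big(R\Gamma(\Sigma_C/H,V)\big)=\sum_j(-1)^j\chi(\omega^j_Y\otimes\cN). \]
\end{pro}

\subsection{Equivariant coherent sheaves}

Put $H_\sigma=G_\sigma\times T$. For an $H_\sigma$-equivariant coherent sheaf $\cE$ on $Y_\sigma$, let $\Ind\cE$ be the direct sum of its translates under $H/H_\sigma$. This sum is locally finite, so it is an equivariant coherent sheaf on $Y$.

\begin{lemma}\label{coh}
Every $H$-equivariant coherent sheaf $\cG$ on $Y$ is small. If $\cG$ is supported on $Y^{(r)}$, its class in the Grothendieck group is a linear combination of classes of sheaves induced from strata $Y_\sigma$ with $\dim\sigma\ge r$.
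\end{lemma}

\begin{proof}
By Shapiro's lemma,
\begin{equation}\label{Shapiro}
R\Gamma(Y/H,\Ind\cE\otimes_{\F_p}V)=R\Gamma\big(H_\sigma,R\Gamma(Y_\sigma,\cE)\otimes_{\F_p}V\big).
\end{equation}
The total cohomology of $\cE$ on $Y_\sigma$ is a finite group, and $T$ has order prime to $p$. So $\Ind\cE$ is small by Lemma \ref{small}.

We prove both assertions by descending induction on $r$, starting from $Y^{(n)}=\emptyset$. As $Y$ is covered by the translates of a quasi-compact open subset, $\cG$ is killed by a power of the ideal of $Y^{(r)}$. We may thus assume that it is a sheaf on $Y^{(r)}$. The map $\cG\to\bigoplus_{\dim\sigma=r}\cG|_{Y_\sigma}$ then has kernel and cokernel supported on $Y^{(r+1)}$, and its target is a finite sum of induced sheaves.
\end{proof}

\subsection{Nearby cycles}

Let $B^j_S\subset Z^j_S\subset\omega^j_S$ be the sheaves of exact and of closed forms, and let $\omega^j_{S,\log}$ be the additive subsheaf generated by products of forms $\dlog y$. These sheaves are zero for $j<0$ and for $j\ge n$. The Cartier operator gives an exact sequence (see \cite{Hyo88} and \cite[Appendix]{Tsu00})
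\begin{equation}\label{Cartier}
0\to\omega^j_{S,\log}\to Z^j_S\xrightarrow{1-\mathrm{C}}\omega^j_S\to0 .
\end{equation}
We fix a primitive $p$-th root of unity in $E$, and use it to identify the sheaf of nearby cycles $\Psi^j=R^j\Psi\F_p$ on $S$ with $R^j\Psi\mu_p^{\otimes j}$. Put $e'=pe/(p-1)$, which is an integer divisible by $p$.

\begin{thm}[Bloch--Kato, Hyodo]\label{BKH}
There is an $H$-equivariant filtration $\Psi^j=U^0\supset U^1\supset\dots\supset U^{e'}=0$, whose graded pieces fit in equivariant exact sequences
\begin{align*}
&0\to\omega^{j-1}_{S,\log}\to\operatorname{gr}^0\to\omega^j_{S,\log}\to0,\\
&0\to\omega_S^{j-2}/Z_S^{j-2}\to\operatorname{gr}^m\to\omega_S^{j-1}/B_S^{j-1}\to0&&(0<m<e',\ p\nmid m),\\
&0\to\omega_S^{j-2}/Z_S^{j-2}\to\operatorname{gr}^m\to\omega_S^{j-1}/Z_S^{j-1}\to0&&(0<m<e',\ p\mid m).
\end{align*}
\end{thm}

\begin{proof}
For a semistable scheme over $\cO_E$, this is \cite[Thm 1.6]{Hyo88}, which extends \cite{BK86}; see also \cite[\S3.3]{Sat07}. The sheaf $\Psi^j$ is generated by symbols of functions invertible on the generic fibre, and for $m\geq1$, $U^m$ is generated by those whose first entry is of the form $1+\varpi_E^mx$. The maps are characterized by explicit formulas on symbols. For instance, when $m\ge1$, the symbols
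\[ \{1+\varpi_E^mx,y_1,\dots,y_{j-1}\}\quad\text{and}\quad\{1+\varpi_E^mx,y_1,\dots,y_{j-2},\varpi_E\} \]
correspond to $x\bigwedge_i\dlog y_i$ in the quotient and in the subsheaf respectively.

\'Etale locally, $\fS$ is the completion of a semistable scheme, and completion does not change nearby cycles \cite[Thm 3.5.13]{Hub96}. A formal function which is invertible on the generic fibre is locally the product of an algebraic one and a function congruent to $1$ modulo $p^3$, and the latter is a $p$-th power. Hence the same formulas hold for formal functions. They involve no choice other than $\varpi_E$. The filtration and the maps are therefore compatible with all \'etale morphisms of formal $\cO_E$-schemes, so they glue over $\fS$ and commute with $H$.
\end{proof}

\begin{pro}\label{arith}
The complex $A=R\Gamma(\Sigma_E/H,V)$ is small, and
\[ \chi(A)=-e\sum_j(-1)^j\chi(\omega^j_Y\otimes\cN). \]
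\end{pro}

\begin{proof}
The specialization map from $\Sigma_E$ to $Y$ is qcqs. Its higher direct images thus commute with direct sums, and with forgetting the group action \cite[Prop. 2.8]{Sch18}. By Lemma \ref{rho}, the Leray spectral sequence reads
\[ H^i(Y/H,\rho_*\Psi^j\otimes_{\F_p}V)\Longrightarrow H^{i+j}(A). \]
The sheaves $\rho_*\omega^j_S$ are coherent. So are $\rho_*B^j_S$ and $\rho_*Z^j_S$, if we let $\cO_Y$ act through the Frobenius. They are small by Lemma \ref{coh}, and $\rho_*\omega^j_{S,\log}$ is small by \eqref{Cartier}. Theorem \ref{BKH} shows that $\rho_*\Psi^j$ is small, and zero for $j>n$. Hence $A$ is small.

Let $w_j$, $b_j$ and $l_j$ be the values of $\chi$ on the direct images of $\omega^j_S$, $B^j_S$ and $\omega^j_{S,\log}$. Note that $\omega_S^{j-1}/Z_S^{j-1}\cong B_S^j$. So, for $m>0$, the piece $\operatorname{gr}^m$ contributes $b_{j-1}+(w_{j-1}-b_{j-1})$ if $p\nmid m$, and $b_{j-1}+b_j$ if $p\mid m$. Exactly $e$ of the integers $0<m<e'$ are prime to $p$. Therefore
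\[ \chi(\rho_*\Psi^j)=(l_{j-1}+l_j)+e\,w_{j-1}+(e'-e-1)(b_{j-1}+b_j). \]
In the alternating sum over $j$, the first and last terms telescope to zero, and we are left with $-e\sum_j(-1)^jw_j$.
\end{proof}

\subsection{Proof of Proposition \ref{compare}}

Put $W^b=H^b(\Sigma_C/H,V)$. By \eqref{flip} and Theorem \ref{Scholze}, $(W^b)^\vee$ is finitely generated over $R$. The spectral sequence of Lemma \ref{descent} lies in the columns $0\le a\le2$, so $H^1(E,W^b)$ is a subquotient of $H^{b+1}(A)$.

Suppose that $W^b\neq0$, and let $\q$ be a generic point of the support of its dual. Lemma \ref{Tate} shows that $\len_\q H^1(E,W^b)^\vee>0$. Hence $H^{b+1}(A)\neq0$, and $\q\in Z_\pi$ because $A$ is small. It follows that $R\Gamma(\Sigma_C/H,V)$ is small.

We can now apply Lemma \ref{Tate} at $\p$ to every $W^b$, and we get $\chi(A)=-ef\cdot\chi(R\Gamma(\Sigma_C/H,V))$. Comparing with Proposition \ref{arith} gives the result. \qed

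\section{The fixed point computation}\label{S5}

We now evaluate the right hand side of Proposition \ref{compare}.

\subsection{Reduction to the irreducible components}

\begin{lemma}\label{residue}
If $\dim\sigma\ge1$, then $\sum_j(-1)^j[\omega^j_Y|_{Y_\sigma}]=0$ in the Grothendieck group of $H_\sigma$-equivariant vector bundles on $Y_\sigma$.
\end{lemma}

\begin{proof}
Choose two vertices $v\ne w$ of $\sigma$. The difference of the residues along $Y_v$ and $Y_w$ vanishes on $\dlog\varpi$. It thus defines a surjection $\omega^1_Y|_{Y_\sigma}\to\cO_{Y_\sigma}$, which is equivariant because $H_\sigma$ fixes $v$ and $w$. Let $\mathcal K$ be its kernel. Then $[\omega^j_Y|_{Y_\sigma}]=[\bigwedge^j\mathcal K]+[\bigwedge^{j-1}\mathcal K]$, and the alternating sum vanishes.
\end{proof}

For a vertex $v$, let $\cN_v$ be the double dual of $\cN|_{Y_v}$. By Lemma \ref{rho}, it agrees with $\cN$ over $Y_v^\circ$, and each of its $N$ isotypic components under $T$ is reflexive of rank one. As $Y_v$ is smooth, $\cN_v$ is a direct sum of line bundles. Consider the virtual $\kappa$-representation of $H_v$
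\[ \tau_v=\sum_{i,j}(-1)^{i+j}\big[H^i\big(Y_v,\Omega^j_{Y_v}(\log\partial_v)\otimes\cN_v\big)\big]. \]

\begin{pro}\label{vertices}
Let $v_1,\dots,v_n$ represent the $G^0$-orbits of vertices. Then
\[ \sum_j(-1)^j\chi(\omega^j_Y\otimes\cN)=\sum_{i=1}^n\chi\big(H_{v_i},\tau_{v_i}\otimes_{\F_p}V\big). \]
\end{pro}

\begin{proof}
The function $\cG\mapsto\sum_j(-1)^j\chi(\omega^j_Y\otimes\cG)$ is additive on equivariant coherent sheaves. By Lemmas \ref{coh} and \ref{residue}, it vanishes on those supported on $Y^{(1)}$. The map $\cN\to\bigoplus_i\Ind\cN_{v_i}$ is an isomorphism outside $Y^{(1)}$, so the function takes the same value on both sides. We conclude by \eqref{Shapiro}.
\end{proof}

\subsection{Fixed points on an open stratum}

In the rest of this section, we extend scalars to $\overline\kappa$. Fix a vertex $v$, the class of a lattice $L$, and a $p$-regular element $g\in G_v$. Let $Z^\circ$ be a connected component of the fixed locus $(Y_v^\circ)^g$. Since $S\to Y$ is a $T$-torsor over $Z^\circ$, there is a unique $t(Z^\circ)\in T$ such that $(g,t(Z^\circ))$ acts trivially on $\rho^{-1}(Z^\circ)$.

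\begin{lemma}\label{fixed}
The map $Z^\circ\mapsto t(Z^\circ)$ is a bijection from the set of connected components of $(Y_v^\circ)^g$ onto $\{t\in T: g\sim t\}$. The $\ell$-adic Euler characteristic with compact support of $Z^\circ$ is $\varepsilon(t(Z^\circ))$.
\end{lemma}

\begin{proof}
As $g$ is $p$-regular, its minimal polynomial $\phi$ over $F$ is irreducible if and only if its minimal polynomial on $L/\varpi L$ is irreducible. An eigenvector of $g$ in $L\otimes\overline\kappa$ is killed by an irreducible factor of the latter. If $\phi$ is reducible, every eigenvector therefore lies in a proper $\F_q$-rational subspace, and both sets are empty.

Assume that $\phi$ is irreducible, of degree $a=n/b$. Then $L/\varpi L$ is a vector space of dimension $b$ over $\F_q[g]\cong\F_{q^a}$, and the $a$ eigenspaces of $g$ are its base changes along the embeddings $\F_{q^a}\to\overline\kappa$ over $\F_q$. The smallest $\F_q$-rational subspace containing an eigenvector is stable under $g$. Hence an eigenvector lies in no $\F_q$-rational hyperplane if and only if it lies in no $\F_{q^a}$-rational hyperplane of its eigenspace.

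The fixed locus thus has $a$ components, each of which is the complement of the $\F_{q^a}$-rational hyperplanes in $\mathbb P^{b-1}$. Over an extension of $\F_{q^a}$ with $x$ elements, this variety has $\prod_{i=1}^{b-1}(x-q^{ai})$ points. Setting $x=1$ gives its Euler characteristic.

Next, we show that $g\sim t(Z^\circ)$. The eigenspace decomposition lifts to $L\otimes\cO_C$, so there is a point $z\in\Omega(C)$ which is fixed by $g$ and specializes into $Z^\circ$. Let $\alpha\in\cM^0(C)$ lie above $z$. As the fibre over $z$ is an $\cO_D^\times$-torsor, there is $d\in\cO_D^\times$ with $(g,d)\alpha=\alpha$. The image of $\alpha$ in $\Sigma(C)$ specializes to a point of $\rho^{-1}(Z^\circ)$ fixed by $(g,d)$, so $t(Z^\circ)$ is the image of $d$ in $T$.

By Theorem \ref{towers}(4), $d\circ\alpha=\alpha\circ g$, whence $\phi(d)\circ\alpha=0$. Since $\alpha\neq0$ and $D$ is a division algebra, $\phi(d)=0$. Thus $t(Z^\circ)\in\F_{q^n}^\times$ is a root of $\phi$ modulo $\varpi$, which means that $g\sim t(Z^\circ)$.

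Finally, $L$ is free over the unramified extension $\cO[g]$ of $\cO$, so there is $h\in G_v$ with $hgh^{-1}=g^q$. It preserves the fixed locus of $g$. Both $(g^q,t(Z^\circ))$ and $(g^q,t(hZ^\circ)^q)$ act trivially over $hZ^\circ$, so that $t(hZ^\circ)^q=t(Z^\circ)$. The image of our map therefore contains all $a$ roots of $\phi$ modulo $\varpi$, and the map is bijective.
\end{proof}

\subsection{The Lefschetz formula}

Let $\gamma$ be an automorphism of a smooth projective variety $X$ over $\overline\kappa$, acting on a vector bundle $\cE$, with finite order prime to $p$. The Lefschetz--Riemann--Roch formula \cite{Don69,BFQ79} states that the Brauer character of $\sum_i(-1)^i[H^i(X,\cE)]$ at $\gamma$ is
\begin{equation}\label{LRR}
\sum_Z\int_Z\frac{\operatorname{ch}_\gamma(\cE|_Z)\operatorname{td}(Z)}{\operatorname{ch}_\gamma(\lambda_{-1}\mathcal C_Z)} .
\end{equation}
Here $Z$ runs through the components of the smooth variety $X^\gamma$, $\mathcal C_Z$ is the conormal bundle, and $\lambda_{-1}=\sum_j(-1)^j\bigwedge^j$. The class $\operatorname{ch}_\gamma$ is the sum of the Chern characters of the eigenbundles of $\gamma$, weighted by the Teichm\"uller lifts of the eigenvalues.

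\begin{pro}\label{tau}
Let $g\in G_v$ be $p$-regular, and let $t\in T$. Then $\beta_{\tau_v}(g,t)=N\varepsilon(t)$ if $g\sim t$, and $\beta_{\tau_v}(g,t)=0$ otherwise.
\end{pro}

\begin{proof}
We apply \eqref{LRR} to $\gamma=(g,t)$ and to the class $\lambda_{-1}(\omega_Y^1|_{Y_v})\otimes\cN_v$. Let $Z$ be a component of $Y_v^g$.

Suppose first that $Z\subset\partial_v$. The vertices $w$ with $Z\subset Y_w$ form a simplex $\sigma$ of positive dimension, and $g\in G_\sigma$. By Lemma \ref{residue}, the contribution of $Z$ is zero.

Otherwise, $Z^\circ=Z\cap Y_v^\circ$ is a component of $(Y_v^\circ)^g$. At a point of $Z$, the element $g$ preserves each branch of $\partial_v$, because it preserves types. We can thus choose local coordinates which are eigenvectors for $g$ and include equations of these branches. The subvariety $Z$ is cut out by the coordinates whose eigenvalue is not $1$, and none of these is the equation of a branch. So $\partial_Z=Z\cap\partial_v$ is a normal crossings divisor, and we have an equivariant exact sequence
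\[ 0\to\mathcal C_Z\to\Omega^1_{Y_v}(\log\partial_v)|_Z\to\Omega^1_Z(\log\partial_Z)\to0, \]
with trivial action on the last term. The denominator in \eqref{LRR} cancels, and the contribution of $Z$ is
\[ \int_Z\operatorname{ch}_\gamma(\cN_v|_Z)\cdot\operatorname{ch}\big(\lambda_{-1}\Omega^1_Z(\log\partial_Z)\big)\cdot\operatorname{td}(Z). \]
The middle factor is the top Chern class of the logarithmic tangent bundle of $Z$. Its degree is the Euler characteristic with compact support of $Z^\circ$, by the logarithmic Gauss--Bonnet formula. Hence only the degree zero terms of the other two factors matter. That of $\operatorname{ch}_\gamma(\cN_v|_Z)$ is the number of fixed points of $\gamma$ in a fibre of $\rho$ over $Z^\circ$, which is $N$ if $t=t(Z^\circ)$ and $0$ otherwise. We conclude by Lemma \ref{fixed}.
\end{proof}

\begin{rem}
This agrees with the theorem of Wang \cite{Wan14}, which identifies $\rho^{-1}(Y_v^\circ)$ with the Coxeter Deligne--Lusztig variety of $\GL_n(\F_q)$.
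\end{rem}

\section{The character identity and its consequences}\label{S6}

\subsection{Transfer of Serre weights}

We keep the setting of \S\ref{setup}. The following theorem contains the first half of Theorem \ref{introA}. It also contains Theorem \ref{introC}, since $\sigma\otimes\pi$ has no higher cohomology on $K$ or $I$ when $\pi|_K$ is injective.

\begin{thm}\label{main}
Let $\pi$ be an admissible $R[G]$-module satisfying \eqref{star}. Then $R\Gamma(P,\cS(\pi))$ is small. For every character $\theta$ of $T$, and at every generic point $\p$ of $Z_\pi$,
\[ \chi\big(\cO_D^\times,\theta\otimes\cS(\pi)\big)=(-1)^{n-1}\,n\cdot\chi\big(K,\JL(\theta)\otimes\pi\big). \]
\end{thm}

\begin{proof}
We have $R\Gamma(P,\cS(\pi))\cong\bigoplus_\theta R\Gamma(\cO_D^\times,\theta\otimes\cS(\pi))$, which is small by \eqref{flip} and Proposition \ref{compare}. Propositions \ref{compare} and \ref{vertices} give
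\[ f\cdot\chi\big(\cO_D^\times,\theta\otimes\cS(\pi)\big)=\sum_{i=1}^n\chi\big(G_{v_i},(\tau_{v_i}\otimes_{\F_p}\theta)^T\otimes_k\pi\big). \]
The Brauer character of $\tau_v\otimes_{\F_p}k$ is the sum of $f$ Galois conjugates of $\beta_{\tau_v}$. By Proposition \ref{tau}, $\beta_{\tau_v}$ takes values in $\Z$, so this sum is $f\beta_{\tau_v}$. Hence the Brauer character of $(\tau_v\otimes_{\F_p}\theta)^T$ is
\[ g\longmapsto\frac fN\sum_{t\in T}\beta_{\tau_v}(g,t)\beta_\theta(t)=f\sum_{t\in T,\ g\sim t}\varepsilon(t)\beta_\theta(t). \]
Conjugate $G_v$ to $K$ by an element of $G$. This preserves matching, as well as the isomorphism class of $\pi$. By \eqref{DL} and Lemma \ref{small}, each of the $n$ terms above is thus equal to $(-1)^{n-1}f\cdot\chi(K,\JL(\theta)\otimes\pi)$.
\end{proof}

For the rest of the paper, $R=k$.

\begin{corro}\label{char}
Let $\pi$ be admissible and satisfy \eqref{star}. Let $t\in T$ have degree $n/b$, and let $g\in K$ match $t$. Then $\Theta_{\cS(\pi)}(t)=(-1)^{b-1}n\cdot\Theta_\pi(g)$.
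\end{corro}

\begin{proof}
The elements of $T$ represent the $p$-regular classes of $\cO_D^\times$. For $s\in T$, choose $g_s\in K$ matching $s$. By \eqref{DL} and \eqref{cV}, Theorem \ref{main} says that, for all $\theta$,
\[ \sum_{s\in T}c_{\cS(\pi)}(s)\beta_\theta(s)=n\sum_{s\in T}\varepsilon(s)c_\pi(g_s)\beta_\theta(s). \]
This is equivalent to $c_{\cS(\pi)}(s)=n\,\varepsilon(s)c_\pi(g_s)$ for all $s$. It remains to take $s=t$ and to divide by $|\varepsilon(t)|=(-1)^{b-1}\varepsilon(t)$.
\end{proof}

\subsection{Iwasawa ranks}

\begin{corro}\label{rank}
If $\pi$ is admissible and satisfies \eqref{star}, then
\[ \sum_i(-1)^{n-1-i}\rk_P\cS^i(\pi)=n\cdot\rk_I\pi. \]
\end{corro}

\begin{proof}
By \eqref{DL}, the Brauer character of $\sum_\theta\JL(\theta)$ vanishes outside the identity, where its value is $\prod_{i=1}^n(q^i-1)=[K:I]$. The same is true of $\Ind_I^Kk$. Summing Theorem \ref{main} over $\theta$ therefore gives
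\[ \chi(P,\cS(\pi))=(-1)^{n-1}n\cdot\chi(I,\pi), \]
and we apply Lemma \ref{rankchi} to both sides.
\end{proof}

\begin{corro}\label{inj}
If $\pi$ is admissible and $\pi|_K$ is injective, then $\rk_P\cS^{n-1}(\pi)=n\cdot\dim_k\pi^I$, and $\rk_P\cS^i(\pi)=0$ for $i\neq n-1$.
\end{corro}

\begin{proof}
By Lemma \ref{rankchi}, $\rk_I\pi=\dim_k\pi^I$. In view of Corollary \ref{rank} and Theorem \ref{Scholze}, it suffices to show that $\cS^i(\pi)$ has rank zero for $i<n-1$. For this, we may restrict scalars to $\F_p$.

Let $\mathbb D$ be Kohlhaase's derived smooth duality \cite{Koh17}, and let $d=n^2[F:\Q_p]$. Over the Iwasawa algebra $\Lambda$ of a compact open subgroup, and up to a twist by a character, we have $(\mathbb DW)^\vee\cong R\Hom_\Lambda(W^\vee,\Lambda)[d]$ for every bounded complex $W$ with admissible cohomology. In particular, $H^i(W)$ and $H^{d-i}(\mathbb DW)$ have the same rank. Moreover, $\mathbb D\pi=\pi'[-d]$, where $\pi'$ is admissible and injective over $K$.

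The duality theorem \cite[Thm 1.2]{HM22} states that $\mathbb D\cS(\pi)\cong\cS(\mathbb D\pi)[2n-2]$, up to a Tate twist. By Theorem \ref{Scholze} applied to $\pi'$, this complex lies in degrees at most $d-(n-1)$. Hence $\cS^i(\pi)$ has rank zero for $i<n-1$.
\end{proof}

Finally, we treat representations with a central character, for which both sides of Corollary \ref{rank} vanish. A superscript $1$ denotes the kernel of the determinant or of the reduced norm.

\begin{corro}\label{SL}
Let $\pi$ be an admissible representation of $G$ with a central character, such that $H^i(I^1,\pi)=0$ for $i\gg0$. Then, for every character $\theta$ of $T$,
\[ \chi\big(D^1,\theta\otimes\cS(\pi)\big)=(-1)^{n-1}n\cdot\chi\big(\SL_n(\cO),\JL(\theta)\otimes\pi\big), \]
and $\sum_i(-1)^{n-1-i}\rk_{P^1}\cS^i(\pi)=n\cdot\rk_{I^1}\pi$.
\end{corro}

\begin{proof}
Let $W$ be the representation of $F^\times$ on the locally constant functions $F^\times/\varpi^\Z\to k$, and put $\pi'=\pi\otimes(W\circ\det)$. Then $\pi'|_K=\Ind_{K^1}^K\pi$, so that $H^i(I,\pi')\cong H^i(I^1,\pi)^{\oplus(q-1)}$. The group $(1+\varpi\cO)I^1$ is open in $G$, and its first factor acts trivially on $\pi$. Hence $\pi'$ is admissible and satisfies \eqref{star}.

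The map $\delta$ of Theorem \ref{towers}(2) identifies the sheaves defined by $W\circ\det$ and $W\circ\Nrd$ on $[\cM/(G\times D^\times)]$. Therefore $\cS(\pi')\cong\cS(\pi)\otimes(W\circ\Nrd)$, and its restriction to $\cO_D^\times$ is $\Ind_{D^1}^{\cO_D^\times}\cS(\pi)$. The first formula follows from Theorem \ref{main} for $\pi'$ and Shapiro's lemma. For the second, we have $\chi(P,\cS(\pi'))=(q-1)\chi(P^1,\cS(\pi))$ and $\chi(I,\pi')=(q-1)\chi(I^1,\pi)$. We conclude by Corollary \ref{rank} for $\pi'$ and Lemma \ref{rankchi}.
\end{proof}

\end{document}
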